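\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\IJac}{J}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Sym}{Sym}
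\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\title{The intermediate Jacobian of a smooth quartic $3$-fold\\ is never a Prym variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be any smooth complex quartic $3$-fold. We prove that the intermediate Jacobian of $X$ has no principally polarized factor in common with a Prym variety, or with a limit of Prym varieties. Farb showed that the intermediate Jacobian of the Klein quartic $3$-fold is not a product of Jacobians; our theorem enlarges both the class of quartics and the class of abelian varieties excluded. The proof constructs points of multiplicity $5$ on the theta divisor, computes their tangent cones, and shows that they are incompatible with the quadrisecant identity for Prym varieties.
\end{abstract}

\section{Introduction}

Let $V$ be a $5$-dimensional complex vector space and let $X=\{F=0\}$ be a smooth quartic hypersurface in the space $\Pb^4=\Pb(V)$ of lines in $V$. Its {\em intermediate Jacobian}
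\[\IJac(X):=H^{2,1}(X)^*/H_3(X;\Zb)\]
is a principally polarized abelian variety (p.p.a.v.) of dimension $30$. A {\em factor} of a p.p.a.v.\ will always mean a direct factor in the category of p.p.a.v.

A connected \'etale double cover of a smooth projective curve also determines a p.p.a.v., its {\em Prym variety}. A {\em generalized Prym variety} is a p.p.a.v., of any dimension $g$, that lies in the closure of the locus of Prym varieties in $\mathcal A_g$. Jacobians of curves are examples, and so are the intermediate Jacobians of standard conic bundles over rational surfaces \cite{B1,B2,Pr}.

\begin{theorem}[{\bf No Prym factors}]
\label{thm:main}
Let $X$ be any smooth quartic $3$-fold. No nonzero factor of $\IJac(X)$ is isomorphic to a factor of a generalized Prym variety. In particular $\IJac(X)$ is not a Prym variety, a limit of Prym varieties, or a product of such.
\end{theorem}

Up to Jacobians of curves, the indecomposable factors of the intermediate Jacobian are birational invariants \cite{CG}. A rationally connected $3$-dimensional conic bundle is birational to a standard one over a rational surface (see \cite{Pr}). Theorem \ref{thm:main} therefore gives the following.

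\begin{corollary}[{\bf No conic bundles}]
\label{cor:conic}
No smooth quartic $3$-fold is birational to a conic bundle. In particular, none is rational.
\end{corollary}

Theorem \ref{thm:main} rests on a description of some singular points of the theta divisor. Griffiths residues identify $H^{2,1}(X)$ with the quotient of $\Sym^3V^*$ by the partial derivatives of $F$, so the tangent space of $\IJac(X)$ is
\[T=\{\xi\in\Sym^3V:\ \xi(\partial_vF)=0\ \text{ for all }v\in V\}.\]
Since $X$ is smooth, $T$ contains no nonzero cube $x^3$. For $t\in V^*$ let $\xi_t\in\Sym^2V$ be the contraction of $\xi$ with $t$, a symmetric $5\times5$ matrix. Call the hyperplane $\{t=0\}$ {\em regular} if $t$ divides no nonzero $\partial_vF$. Equivalently, $\xi\mapsto\xi_t$ maps $T$ onto $\Sym^2V$.

A {\em determinantal sextic} is a curve $Z$ that is cut out, in a hyperplane, by the maximal minors of a $3\times4$ matrix of linear forms. It has degree $6$ and arithmetic genus $3$. Write $h$ for the hyperplane class and $\AJ$ for the Abel--Jacobi map.

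\begin{theorem}[{\bf Quintuple points}]
\label{thm:theta}
To each determinantal sextic $Z$ on a smooth quartic $3$-fold $X$ one can attach a divisor $\Theta_Z\subset\IJac(X)$, depending holomorphically on $(X,Z)$, so that:
\begin{enumerate}
\item $\Theta_Z=\Theta-c$, where $\Theta$ is a symmetric theta divisor and $2c=\AJ(2Z-3h^2)$.
\item If the hyperplane $\{t=0\}$ containing $Z$ is regular, then $\Theta_Z$ has multiplicity $5$ at the origin, with tangent cone $\{\xi\in T:\det\xi_t=0\}$.
\end{enumerate}
\end{theorem}

\bigskip
\noindent
{\bf Context. }For a {\em general} quartic $3$-fold, degeneration arguments show that $\IJac(X)$ is not a product of Jacobians; see Beauville \cite{B2}, Tyurin \cite{T} and Bardelli \cite{Ba}. Farb \cite{Fa} proved the same for an explicit smooth quartic, the Klein quartic, using its automorphisms. Zhang's survey \cite{Zh} of November 2026 records nothing further for smooth quartics, even for Jacobians. The subject of this paper is the larger class of Prym varieties, which is the class relevant to conic bundles. Corollary \ref{cor:conic} itself is known, by the method of Iskovskih--Manin \cite{IM}.

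Singularities of the theta divisor were used by Beauville \cite{B3} for cubic $3$-folds and by Voisin \cite{V} for quartic double solids. Our choice of $\Theta_Z$ is an instance of an idea of Witten and Hopkins--Singer \cite{HS}: a lift of the Wu class singles out a theta divisor. We show that the leading Taylor coefficient of the theta function, divided by an eighth root of the discriminant, is a polynomial in $F$. This imitates Klein's sigma functions of curves. The quadrisecant identity is due to Fay \cite{Fay} and Beauville--Debarre \cite{BD}, and the limiting forms of it that we use are equations of the coupled KP hierarchy of Hirota--Ohta \cite{HO}.

\section{Proof of Theorem \ref{thm:theta}}
\label{section:theta}

Fix $H=\{t=0\}$, and split $V$ so that forms on $H$ become forms on $\Pb^4$. A determinantal sextic $Z\subset H$ lies on $X$ exactly when
\[F=f+tG,\qquad f=\det M,\]
where $G$ is a cubic form and $M$ is a $4\times4$ matrix of linear forms on $H$ whose first three rows define $Z$. Let $\cB$ be the Zariski open set of pairs $(M,G)$ for which $X$ is smooth and these rows define a curve. Put $S=X\cap H$ and $\alpha=2Z-3h^2$, viewed as a $1$-cycle on $S$. Row operations on $M$ move $Z$ in its linear system on $S$, and $M$ gives a resolution
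\begin{equation}
\label{eq:ulrich}
0\to\cO_H(-1)^4\to\cO_H^4\to\cO_S(Z)\to0.
\end{equation}
If $Z$ is smooth then so are $S$ and $X$, for a general fourth row and a general $G$.

\subsection{The divisor $\Theta_Z$}

Suppose first that $S$ is smooth. Then $X\setminus S$ is the Milnor fiber of the cone over $S$, so $H_3(X\setminus S;\Zb)$ has a distinguished basis of vanishing cycles. Let $q$ be the $\Zb/2\Zb$-valued quadratic refinement of the intersection form that equals $1$ on this basis. By the Picard--Lefschetz formula $q$ equals $1$ on every vanishing cycle, so it is invariant under the monodromy of pairs $(X,S)$. Taking tubes gives an exact sequence
\[H_2(S;\Zb)\to H_3(X\setminus S;\Zb)\to H_3(X;\Zb)\to0.\]
The pullback of $q$ to $H_2(S;\Zb)$ is linear and monodromy invariant. It is thus a class in $H^2(S;\Zb/2\Zb)$ orthogonal to the vanishing cycles of $S$, and so is $0$ or $h$. It is not $0$, since the monodromy group of smooth quartic $3$-folds is ${\rm Sp}_{60}(\Zb)$ \cite{B4}, which preserves no quadratic refinement.

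Choose a $3$-chain $\sigma$ in $X$ with boundary $\alpha$, and let $\nu_\sigma=\int_\sigma\in T$. Since $\alpha\equiv h$ mod $2$ on $S$, the form $q_\sigma(x):=q(x)+\sigma\cdot x$ descends to $H_3(X;\Zb)$. Quadratic refinements on this lattice correspond to theta characteristics. With $\tau$ the period matrix, define $\Theta_Z$ to be the divisor of
\begin{equation}
\label{eq:theta}
\theta(z):=\theta[q_\sigma](z+\tfrac12\nu_\sigma,\tau).
\end{equation}
Adding a cycle to $\sigma$ changes the characteristic and the argument by the same half-period, so $\Theta_Z$ is independent of $\sigma$. It depends on $Z$ only through its linear equivalence class on $S$.

The divisors satisfying Theorem \ref{thm:theta}(1) form a finite unramified cover of $\cB$. We have constructed a section of this cover over a dense Zariski open set, and such a section extends to all of $\cB$. It remains to prove (2).

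\subsection{The multiplicity}

\begin{lemma}
\label{lemma:upper}
If $S$ is smooth and $G$ is general then $\Theta_Z$ has multiplicity at most $5$ at the origin.
\end{lemma}

\begin{proof}
Consider the quartics $X_\epsilon=\{\epsilon f+tG=0\}$. Let $W=\{G=0\}$, let $Y=W\cap H$, and let $C=Y\cap S$. These are a smooth cubic $3$-fold, a smooth cubic surface, and a smooth curve with $K_C=\cO_C(3)$. Blowing up the ideal $(\epsilon,t)$ makes the family semistable. Its central fiber is $\tilde H\cup_YW$, where $\tilde H$ is the blow-up of $H$ along $C$, and $S$ specializes into $\tilde H\setminus Y$.

Let $\Lambda=h^\perp\subset H_2(Y;\Zb)$ be the $E_6$ lattice, with its positive definite form $\langle\,,\rangle$. The Mayer--Vietoris sequence shows that the monodromy filtration on $H_3(X_\epsilon;\Zb)$ has graded pieces
\[H_2(Y;\Zb)/\Zb h=\Lambda^*,\qquad H_1(C;\Zb)\oplus H_3(W;\Zb),\qquad\Lambda.\]
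The first piece consists of the tubes over cycles in $Y$, and the monodromy pairing on the last is $\langle\,,\rangle$. So $\IJac(X_\epsilon)$ degenerates to an extension of $\IJac(C)\times\IJac(W)$ by the torus with character group $\Lambda$. Up to signs, the extension class sends $v\in\Lambda$ to its Abel--Jacobi images on the two components \cite{Ca}, namely $a_C(v)=\cO_C(v)$ and $a_W(v)\in\IJac(W)$.

The cycle $\alpha$ is null-homologous in $\tilde H$, and hence in $\tilde H\setminus Y$ because $H_1(Y;\Zb)=0$. Choose $\sigma$ there and carry it to nearby fibers. Then $\nu_\sigma$ is holomorphic at $\epsilon=0$, and its limit maps to $(\cO_C(\alpha),0)\in\IJac(C)\times\IJac(W)$; see \cite{GGK}. On tubes $q_\sigma$ agrees with $q$. This restriction is an element of $\Lambda/2\Lambda$ fixed by the monodromy group $W(E_6)$ of $Y$, so it is zero. The Fourier expansion of \eqref{eq:theta} in the torus variable $w$ is therefore
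\[\theta_\epsilon(w,z',z'')=\sum_{v\in\Lambda}\epsilon^{\langle v,v\rangle/2}e^{2\pi iv(w)}\vartheta_v(z',z'',\epsilon),\]
where
\[\vartheta_v(z',z'',0)=c_v\,\theta_C(z'\pm a_C(v))\,\theta_W(z''\pm a_W(v)),\qquad c_v\neq0.\]
Here $\theta_W$ defines a theta divisor of $\IJac(W)$, and $\theta_C$ defines $\{z':h^0(C,L\otimes z')>0\}$ for some $L$ with $L^2=K_C(\alpha)=\cO_C(2Z)$. The $2$-torsion point $L(-Z)$ is monodromy invariant as $G$ varies. It is trivial, since vanishing cycles generate the homology of $C\in|\cO_S(3)|$. So $L=\cO_C(Z)$.

Let $v$ be a root of $\Lambda$. By Riemann--Roch and Serre duality, $\cO_Y(v)$ and $\cO_Y(v-h)$ have no cohomology. Restricting \eqref{eq:ulrich} to $Y$ and twisting by $v$ gives $h^0(C,L(v))=0$, so that $\theta_C(\pm a_C(v))\neq0$. The theta divisor of $\IJac(W)$ has only one singular point \cite{B3}. The roots are differences of lines, and distinct lines have distinct Abel--Jacobi images \cite{B3}, so $a_W$ is nonzero on roots. As some root is a sum of two roots, $a_W$ is not constant on them. Hence there is a root $v_0$ such that $\vartheta_{v_0}(z',z'',0)$ has multiplicity at most $1$ at the origin.

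Let $\partial$ be the derivative in $w$ that multiplies $e^{2\pi iv(w)}$ by $\langle v,v_0\rangle$. The operator $\partial(\partial-1)(\partial+1)(\partial+2)$ kills the terms indexed by $0$ and by the roots other than $v_0$. Thus
\[\lim_{\epsilon\to0}\epsilon^{-1}\partial(\partial-1)(\partial+1)(\partial+2)\theta_\epsilon=24\,e^{2\pi iv_0(w)}\vartheta_{v_0}(z',z'',0).\]
It follows that $\theta_\epsilon$ has multiplicity at most $4+1$ for small $\epsilon\neq0$.
\end{proof}

\begin{lemma}
\label{lemma:constant}
Let $Z$ be smooth. There is a nonzero quintic form $P_Z$ on $\Sym^3V$ such that, for every smooth quartic $X\supset Z$, the Taylor series of \eqref{eq:theta} is a nonzero multiple of $P_Z|_T$ plus terms of higher degree.
\end{lemma}

\begin{proof}
We work over the projective space $|I_Z(4)|=\Pb^{47}$. Since $Z$ is smooth and cut out by cubics, the quartics singular at a point of $H$ have codimension at least $2$. So the discriminant $\Delta$ is irreducible, and its general member has a single node $x\notin H$ and has $S$ smooth. Until the last paragraph we ignore subsets of codimension $2$.

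Let $\cL$ be the restriction of $\cO(\Theta_Z)$ to the zero section. Near a general point of $\Delta=\{y=0\}$, choose $\sigma$ to have intersection number zero with the vanishing cycle $\delta$. Then $\nu_\sigma$ extends holomorphically, and $q_\sigma(\delta)=1$. Taking $\delta$ as the first basis vector, we get
\begin{equation}
\label{eq:node}
\theta(z)=y^{1/8}\bigl(e^{\pi iz_1}\theta_1+e^{-\pi iz_1}\theta_2+O(y)\bigr),
\end{equation}
with $\theta_1,\theta_2$ independent of $z_1$. Extend $\cL$ across $\Delta$ by using $y^{-1/8}\theta$ as local equation. Let $\cE$ be the canonical extension of the bundle $H^{2,1}$, and let $m$ be the multiplicity of $\theta$ at the origin for general $X$. The Taylor coefficient of degree $m$ is a nonzero section of $\cL\otimes\Sym^m\cE$.

We compute degrees on a general pencil. Its total space $\cX\subset\Pb^4\times\Pb^1$ is smooth and has $5\cdot3^4=405$ nodal fibers. Let $\cE_0$ be the cokernel of the map $V\otimes\cO(-1)\to\Sym^3V^*\otimes\cO$ given by the partial derivatives. The residues of forms with a double pole along $X$ have periods of logarithmic growth at $\Delta$. So they define a generically bijective map $\cE_0(2)\to\cE$, whose source has degree $65$. On the other hand $h^1(\Pb^1,\cE^*)=h^{1,3}(\cX)$ by \cite{Zu}. This number is $35$, because $\cX$ is the blow-up of $\Pb^4$ along a $(4,4)$ complete intersection. Riemann--Roch gives $\deg\cE\leq65$, and so $\cE=\cE_0(2)$.

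Let $\cP$ be the restriction of the Poincar\'e bundle to the diagonal, and let $\nu=\AJ(\alpha)$. The transformation law of theta functions, together with \eqref{eq:node}, gives
\[8\deg\cL=\deg\nu^*\cP+4\deg\cE-405.\]
The first term on the right is the height of $\nu$. It equals the self-intersection of $2(Z\times\Pb^1)-3h^2$ on $\cX$: both numbers are nonnegative, and both are, up to sign, the cup square of the cohomology class of $\nu$. Let $p$ be the class of a point of $\Pb^1$. The normal bundle of $Z$ in $\Pb^4$ has degree $34$, and $\cX$ has class $4h+p$, so
\[(Z\times\Pb^1)^2=\int_{Z\times\Pb^1}\frac{1+c_1(N_{Z/\Pb^4})}{1+4h+p}=48-34=14.\]
Also $(Z\times\Pb^1)\cdot h^2=0$ and $h^4=1$. The height is thus $56+9=65$, and
\[\deg\cL=(65+260-405)/8=-10.\]

Let $\cU\subset\Pb^{47}$ be the set where the five partial derivatives are independent. Its complement has codimension at least $12$. Indeed, the equation $\partial_vF=0$ imposes $15$ conditions on $G$ if $t(v)=0$, and determines $G$ from $f$ otherwise. By the theorems of Remmert--Stein and Hartogs, $\cL$ extends to $\cO(-10)$ and our Taylor coefficient extends to a section of $(\Sym^m\cE_0)(2m-10)$ over $\cU$. The Koszul resolution of $\Sym^m\cE_0$ has length at most $5$, and $H^i(\cU,\cO(k))=0$ for $1\leq i\leq5$. So the section lifts to
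\[\Sym^m(\Sym^3V^*)\otimes H^0(\Pb^{47},\cO(2m-10)).\]
Hence $m\geq5$. By Lemma \ref{lemma:upper} we have $m=5$, and the lift is a constant $P_Z$.
\end{proof}

\subsection{The tangent cone}

\begin{proof}[Proof of Theorem \ref{thm:theta}(2)]
We first show that, up to a scalar, $P_Z$ is the same for all general $Z\subset H$. Let $Z$ and $Z'$ come from two triples of rows of one general matrix $M$. Then $\Theta_Z=\Theta_{Z'}$, so $P_Z/P_{Z'}$ is constant on $T$ for general $G$.

Two general elements $\xi,\xi'\in\Sym^3V$ lie in a common such $T$. Indeed, the conditions $\xi,\xi'\in T$ are ten affine-linear equations on $G$. They are independent, as one sees by taking $\xi,\xi'$ to be cubes of points outside $H$. So the triples $(\xi,\xi',G)$ have a component of dimension $95$ dominating the pairs $(\xi,\xi')$. It also dominates the $35$-dimensional space of cubics $G$, since the fibers have dimension $60$ except over the $4$-dimensional family of cones over $S$. Thus $P_Z/P_{Z'}$ is constant. Replacing one row at a time proves the claim.

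Call the common form $P$. It is semi-invariant under the stabilizer of $H$ in ${\rm GL}(V)$. This group acts transitively on the independent $5$-tuples of points of $\Pb^4\setminus H$. So the polarization of $P$ is given, up to a scalar, by
\[P(x_1^3,\dots,x_5^3)=\det(x_1,\dots,x_5)^b\prod_it(x_i)^{3-b}\]
for some $0\leq b\leq3$. By symmetry $b$ is even. Suppose that $b=0$. At a quartic with a node $x\notin H$, the $z_1$-axis in \eqref{eq:node} is spanned by $x^3$, and $P(x^3)\neq0$. Then a combination of $e^{\pi iz_1}$ and $e^{-\pi iz_1}$ vanishes to order exactly $5$, which is impossible. So $b=2$, that is, $P(\xi)=\det\xi_t$.

By continuity, on the part of $\cB$ where $H$ is regular we have locally $\theta=\rho\det\xi_t+(\text{higher terms})$ for a holomorphic function $\rho$. By Lemma \ref{lemma:constant}, $\rho\neq0$ whenever the first three rows of $M$ are general. So any component of $\{\rho=0\}$ is defined by a polynomial in these three rows. Such a component is also invariant under row operations, which is absurd. Thus $\rho$ has no zeros.
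\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{section:main}

We first use lines to find determinantal sextics on every smooth quartic. We then study what the quadrisecant identity says at a point with the tangent cone of Theorem \ref{thm:theta}.

\subsection{Lines and sextics}

Fix a smooth quartic $X$. Every surface in $X$ is a hypersurface section. The Gauss map of $X$ is finite, so hyperplane sections are irreducible and have isolated singularities. The scheme $\Gamma$ of lines on $X$ has pure dimension $1$ and Pl\"ucker degree $320$; see \cite{Co}.

Let $\Gamma_j$ be the reduced components of $\Gamma$ and $m_j$ their multiplicities. Let $\Sigma_j\in|n_jh|$ be the surface swept out by $\Gamma_j$. As $X$ contains no plane or quadric surface, the $\Sigma_j$ are distinct and singly ruled, so $\sum m_jn_j=80$. Call $\Gamma_j$ a {\em cone} if its lines pass through one point. In that case $\Sigma_j$ is the tangent hyperplane section at that point, and is a cone over a smooth plane quartic.

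\begin{lemma}
\label{lemma:mult}
Each $m_j$ is at most $2$. Hence $\sum n_j\geq40$.
\end{lemma}

\begin{proof}
Suppose $m_j>1$ and let $L\in\Gamma_j$ be general. Its normal bundle is $\cO(1)\oplus\cO(-2)$. So in suitable coordinates $L=\{y=y_1=y_2=0\}$ and $F=y_1A_1+y_2A_2+y^2B$, where the cubics $A_i$ have no common zero on $L$. Near $L$, the scheme $\Gamma$ is a curve in the plane $H^0(\cO_L(1))$. The quadratic part of its equation is $\ell\mapsto\ell^2B|_L$, with values in the socle of $\Cb[x_0,x_1]/(A_1|_L,A_2|_L)$. By Gorenstein duality this is nonzero, and $m_j=2$, unless $B|_L=0$.

Suppose that $B|_L=0$, so that $F$ restricted to $\Pi=\{y_1=y_2=0\}$ vanishes to order $3$ along $L$. First-order deformations of $L$ stay in $\Pi$, so $\Sigma_j$ is developable. It is not a cone, since a general point of a smooth plane quartic is not a flex. So $L=\langle p,p'\rangle$ and $\Pi=\langle p,p',p''\rangle$ for a curve $p(s)$. Differentiate the identity $(\partial_{p''}F)(p+\lambda p')=0$ with respect to $s$. The Hessian term vanishes by our assumption, leaving $(\partial_{p'''}F)|_L=0$. Thus $p'''\in\Pi$, so $\Sigma_j$ is a plane, a contradiction.
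\end{proof}

The number $24$ in the next proof is classical; compare \cite{BM}.

\begin{lemma}
\label{lemma:generate}
Let $\phi$ be a nonzero homomorphism from $\IJac(X)$ to an abelian variety, and let $I$ be the set of $j$ for which $\phi\circ\AJ$ is nonconstant on $\Gamma_j$. Then the images of these $\Gamma_j$, translated to pass through $0$, generate the image of $\phi$. If all of them are cones then $|I|\geq4$.
\end{lemma}

\begin{proof}
Let $N_j$ be the endomorphism of $H_3(X;\Qb)$ induced by the correspondence $\bigcup_{L\in\Gamma_j}L\times L$. It is the cylinder map of the normalization of $\Gamma_j$ composed with its transpose. Blow up the diagonal of $X\times X$, with exceptional divisor $E$. The restriction of $F$ to the line through $x$ and $y$, divided by the equations of $x$ and $y$, is a section of a rank $3$ bundle with Chern roots
\[3h_1+h_2-2E,\qquad2h_1+2h_2-3E,\qquad h_1+3h_2-4E.\]
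Its zero scheme is the fiber square of the universal line over $\Gamma$. Pushing the top Chern class forward to $X\times X$ gives
\begin{equation}
\label{eq:24}
\sum m_jN_j=\pm24.
\end{equation}
This proves the first claim.

If $\Gamma_j$ is a cone, blow up its vertex. Then $\Sigma_j$ becomes a smooth ruled surface whose normal bundle has degree $1-4=-3$ on the rulings, so $N_j^2=\pm3N_j$. Being self-adjoint, $N_j$ has norm $3$ in the Hodge metric. Let $\pi$ be the orthogonal projection with the same kernel as $\phi_*$. Then $\pi N_j=0$ for $j\notin I$. So \eqref{eq:24} and Lemma \ref{lemma:mult} give $24\leq6|I|$.
\end{proof}

Call $(j,k)$ a {\em skew pair} unless $j=k$ and $\Gamma_j$ is a cone. For a skew pair, general lines $L_1\in\Gamma_j$ and $L_2\in\Gamma_k$ are disjoint. (For $j\neq k$, note that $L_1\cap\Sigma_k$ is finite.) Let $\cT_{jk}\subset\Pb(V^*)$ be the closure of the set of hyperplanes $\langle L_1,L_2\rangle$. A line in the smooth locus of a quartic surface cannot move, so a hyperplane section with infinitely many lines is a cone. It follows that $\cT_{jk}$ is a surface. Write $L^\perp$ for the plane of hyperplanes containing a line $L$.

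\begin{lemma}
\label{lemma:cubic}
Let $\psi$ be a form of degree at most $3$ on $V^*$.
\begin{enumerate}
\item Fix $j$. If $\psi$ vanishes on $\cT_{jk}$ for all skew pairs $(j,k)$, then it vanishes on $L^\perp$ for all $L\in\Gamma_j$.
\item If $\psi$ vanishes on every $\cT_{jk}$ then $\psi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cT\subset\Pb(V^*)$ be irreducible of dimension at least $2$, and let $S$ be the section of $X$ by a general $t\in\cT$. We claim that $S$ has only rational double points and contains at most $25$ lines.

Since the Gauss map is finite, the second fundamental form of $X$ has rank at least $2$ outside a set of dimension at most $1$. So $S$ has only $A_n$ singularities. Choose a $2$-dimensional space of tangent vectors $\dot t$ to $\cT$ at $t$, and let $\ell$ be the line on which $t$ and all these $\dot t$ vanish. As $t$ is general, each line $L\subset S$ deforms with $t$. As $\dim\Gamma=1$, it is stationary in some direction $\dot t\neq0$, and then $\dot t|_L=0$. So every line of $S$ meets $\ell$.

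At most $4$ lines pass through a smooth point of $S$, and at most $8$ through a double point. This gives at most $16$ lines if $\ell\not\subset S$. If $\ell\subset S$, projection from $\ell$ gives a genus one fibration on the K3 resolution of $S$. The other lines are components of its singular fibers, so there are at most $24$ of them. This proves the claim.

(1) Let $L_1\in\Gamma_j$ be general and let $\Pi\supset L_1$ be a general plane. The cubic curve residual to $L_1$ in $X\cap\Pi$ meets $\Sigma_k$ in $3(n_k-\delta_{jk})$ general points of $\Sigma_k$ outside $L_1$. So at least $3(40-1)=117$ lines $L_2$ disjoint from $L_1$ meet $\Pi$. Each hyperplane $\langle L_1,L_2\rangle$ contains $\Pi$ and is a general point of some $\cT_{jk}$. If $\psi$ does not vanish on $L_1^\perp$ then there are at most three such hyperplanes. They contain at most $75$ lines, a contradiction.

(2) By (1), $\psi$ vanishes on the hypersurface $\bigcup_{L\in\Gamma}L^\perp$. A general plane meets at least $160$ lines of $X$, and spans with each of them a general point of a component of this hypersurface. If $\psi\neq0$ we again get at most $75$ lines.
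\end{proof}

\begin{lemma}
\label{lemma:sextics}
For each skew pair $(j,k)$ there is an irreducible family $\cH_{jk}$ of determinantal sextics on $X$, lying in regular hyperplanes, such that:
\begin{enumerate}
\item The closure of the set of these hyperplanes contains $\cT_{jk}$ and has dimension at least $3$.
\item The closure of $\AJ(\cH_{jk})$ contains a translate of $-\AJ(\Gamma_j)-\AJ(\Gamma_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A smooth quadric surface containing disjoint lines $L_1\in\Gamma_j$ and $L_2\in\Gamma_k$ meets $X$ in $L_1+L_2+Z_0$, where $Z_0$ has type $(2,4)$. These curves $Z_0$ form an irreducible family of dimension $2+3=5$. Choose a component of the Hilbert scheme of $X$ containing this family. It has dimension at least $\chi(N_{Z_0/X})=6$.

The groups $H^1(\cO_{Z_0}(d))$ vanish for $d\geq1$, and in $\Pb^3$ the groups $H^1(I_{Z_0}(d))$ vanish for $d\neq2$. So a curve $Z$ near $Z_0$ spans a hyperplane and has the same vanishing. If $Z$ lies on a quadric surface then it is again residual to two lines, and such curves form a family of dimension $5$. A general $Z$ therefore lies on no quadric surface. Since $\chi(I_Z(2))=0$, we get $H^1(I_Z(2))=0$. Thus $Z$ is arithmetically Cohen--Macaulay and $3$-regular, and it is a determinantal sextic by the Hilbert--Burch theorem.

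By construction (2) holds, and the closure in (1) contains $\cT_{jk}$. So the general hyperplane section that occurs is a K3 surface with rational double points. On it $Z$ moves only in its linear system, which has dimension $3$ by \eqref{eq:ulrich}. This gives (1).

It remains to see that the irregular hyperplanes form a set of dimension at most $1$. Otherwise the reducible cubics $tB$ among the $\partial_vF$ form a cone of dimension at least $3$. Its tangent space at a general point lies in the ideal $(t,B)$. So three independent partial derivatives vanish on the surface $t=B=0$. The other two have a common zero there, contradicting the smoothness of $X$.
\end{proof}

\subsection{The quadrisecant identity}

Let $A$ be a p.p.a.v.\ with theta function $\theta$. A {\em quadrisecant curve} in $A$ consists of a smooth connected projective curve $C$, an involution $\iota$ of $C$, and a nonconstant morphism $u:C\to A$ with $u\circ\iota=-u$, having the following property. For all $u_1,\dots,u_4\in T_0A$ lying over points of $u(C)$, the four functions
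\begin{equation}
\label{eq:quad}
\begin{array}{ll}
\theta(z)\,\theta(z+u_1+u_2+u_3+u_4),&\quad\theta(z+u_1+u_2)\,\theta(z+u_3+u_4),\\[2pt]
\theta(z+u_1+u_3)\,\theta(z+u_2+u_4),&\quad\theta(z+u_1+u_4)\,\theta(z+u_2+u_3)
\end{array}
\end{equation}
are linearly dependent. This property is unaffected by translating $\theta$.

\begin{lemma}
\label{lemma:prym}
If $A$ has a nonzero factor in common with a generalized Prym variety, then $A$ has a nonzero Jacobian factor or contains a quadrisecant curve.
\end{lemma}

\begin{proof}
By Beauville \cite[\S\S5--6]{B1}, a generalized Prym variety is a product of Jacobians and of Prym varieties of pairs $(\tilde C,\iota)$ of type $(*)$. This means that $\tilde C$ is a connected nodal curve, the fixed points of $\iota$ are exactly the nodes, and $\iota$ does not exchange the branches at any node.

Let $C$ be the normalization of a component of such a $\tilde C$; it is preserved by $\iota$. There is a map $u$ from $C$ to the Prym variety with $u(x)+u(y)=\cO(x+y-\iota x-\iota y)$ at smooth points of $\tilde C$, and it satisfies $u\circ\iota=-u$. For smooth $\tilde C$, the dependence of \eqref{eq:quad} is the quadrisecant identity of \cite{Fay,BD}; see also \cite{GK}. It holds for all pairs of type $(*)$ by continuity, since these pairs and their Prym varieties are limits of smooth ones.

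The $1$-forms on the Prym variety are the anti-invariant forms on $\tilde C$. So for each nonzero factor, some $u$ has nonconstant projection to it. Fixing the other variables in \eqref{eq:quad} shows that this projection is a quadrisecant curve. Finally, a quadrisecant curve in a factor of $A$ is one in $A$. Now apply this to an indecomposable common factor.
\end{proof}

We use Hirota's notation $D_U^k\,\theta_1\cdot\theta_2=\frac{d^k}{d\epsilon^k}\theta_1(z+\epsilon U)\theta_2(z-\epsilon U)|_{\epsilon=0}$.

\begin{lemma}
\label{lemma:hirota}
Let $P(g)=\det g$ on $\Sym^2V$, let $N\in\Sym^2V$ have rank $r$, and let $k\in\{1,2\}$. The form $D_N^{2k}P\cdot P$ is nonzero if $r\geq k$. If $r>k$ it is not a product of two forms of equal degree.
\end{lemma}

\begin{proof}
Take $N={\rm diag}(1,\dots,1,0,\dots,0)$, and let $n$ be the upper left $r\times r$ block of $g^{-1}$. Then
\[P(g+\epsilon N)P(g-\epsilon N)=P(g)^2\det(1-\epsilon^2n^2).\]
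The coefficient of $\epsilon^{2k}$ in the last factor is nonzero for $r\geq k$. For $r>k$ it is an irreducible polynomial in $n$. Indeed, for $k=1$ it is a quadric of rank at least $3$. For $k=2$ it restricts on diagonal matrices to $\sum_{i<j}n_i^2n_j^2$, which is irreducible by Eisenstein's criterion.

Inversion is an isomorphism on $\{P\neq0\}$. So $D_N^{2k}P\cdot P$ is a power of the irreducible quintic $P$ times an irreducible form. As its degree is $8$ or $6$, the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:local}
Let $u:C\to A$ be a quadrisecant curve, and write $U(s)=u'(s)$ in a local coordinate. There is a finite set $\Omega\subset C$ with the following property. Let $\Theta=\{\theta=0\}$ be any translate of the theta divisor whose leading term at the origin is $P=\det\circ g$, for a linear surjection $g:T_0A\to\Sym^2V$. Suppose that $N(s):=g(U(s))$ has rank at least $2$ for general $s$. Then:
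\begin{enumerate}
\item For general $s$ the rank is $2$, so that $N(s)=e(s)e'(s)$ with $e(s),e'(s)\in V$ independent.
\item $(2u)^*\cO(\Theta)\cong K_C^2(D)$ for a divisor $D$ supported on $\Omega\cup\{s:\rank N(s)<2\}$.
\item Either $L(s):=\langle e(s),e'(s)\rangle$ is constant, or the $N(s)$ have a common linear factor.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $g$ as a variable symmetric matrix. A dot denotes $d/ds$.

\step{Step 1: proof of (1) and (2).}
Fix a general $s$ and distinct real numbers $n_1,\dots,n_4$ with sum zero. Put $u_i=u(s+\lambda n_i)$ in \eqref{eq:quad}. After translating $z$, the four functions become $B(w_0),\dots,B(w_3)$, where $B(w)=\theta(z+w)\theta(z-w)$. Here $w_0\to2u(s)$ as $\lambda\to0$, and for $\{i,j,k\}=\{1,2,3\}$,
\[w_i=\lambda a_iU+\tfrac12\lambda^2a_ja_k\dot U+O(\lambda^3),\qquad a_i=n_1+n_{i+1}.\]
Put $c_1=a_2^2-a_3^2=(n_1-n_2)(n_3-n_4)$, $c_2=a_3^2-a_1^2$ and $c_3=a_1^2-a_2^2$. Then $\sum c_i=\sum c_ia_i^2=0$ and $\sum c_ia_i^4\neq0$. So the functions
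\[\lambda^{-4}\sum_{i=1}^3c_iB(w_i),\qquad\lambda^{-2}(B(w_1)-B(w_2)),\qquad B(w_1),\qquad B(w_0)\]
are holomorphic in $\lambda$. Choose a linear relation among them that is holomorphic in $\lambda$ and nontrivial at $\lambda=0$. At $\lambda=0$ it reads
\begin{equation}
\label{eq:first}
\bigl(\alpha(D_U^4+E)+\beta D_U^2+\gamma\bigr)\theta\cdot\theta=\kappa\,\theta(z+2u(s))\,\theta(z-2u(s)),
\end{equation}
where $E$ is a Hirota operator of order $2$.

Since $-u(s)=u(\iota s)$ and $s$ is general, the two factors on the right have the same multiplicity at $z=0$. If $\alpha=0$ then Lemma \ref{lemma:hirota} with $k=1$ forces $\beta=0$. But then $2u(s)=0$ in $A$, which is false. So $\alpha\neq0$. Lemma \ref{lemma:hirota} with $k=2$ now gives $\kappa\neq0$ and proves (1).

Let $R(s)=\partial_U^2P$. It vanishes exactly when $\rank N(s)<2$. Otherwise it is a multiple of the irreducible cubic $\det(g|_{L(s)^\perp})$, where $L(s)^\perp\subset V^*$ is the annihilator. The left side of \eqref{eq:first} has leading term $6\alpha R^2$. So $\theta(z\pm2u(s))$ has leading term $f_\pm(s)R(s)$, with $f_+f_-=6\alpha/\kappa$.

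The $f_\pm$ are meromorphic sections of $(\pm2u)^*\cO(\Theta)\otimes K_C^{-2}$, holomorphic wherever $R(s)\neq0$. Equation \eqref{eq:first} holds with the same coefficients for every translate of $\theta$. So the set $\Omega$ of zeros and poles of $f_+f_-$ does not depend on $\Theta$. The divisor of $f_+$ gives (2).

\step{Step 2: $\theta$ has multiplicity $3$ at $u(x)+u(y)$ for general $x,y$.}
This multiplicity $m$ is at most $3$, by Step 1. Let $Q(x,y)$ be the degree $m$ term of $\theta(z+u(x)+u(y))$. It is symmetric in $x$ and $y$, so it vanishes to an even order $2d$ along the diagonal.

Suppose that $m\leq2$, so that $d\geq1$. The first function in \eqref{eq:quad} vanishes at $z=0$ to order at least $5>2m$. Take the terms of degree $2m$ in the relation chosen in Step 1, and let $\lambda\to0$. Since $\alpha\neq0$ we get
\[c_1^{2d+1}+c_2^{2d+1}+c_3^{2d+1}=0.\]
This is impossible for nonzero real numbers with sum zero. So $Q(x,y)$ is a cubic form, and $Q(s,s)=f_+(s)R(s)$.

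\step{Step 3: the common zeros of $P$, $\partial_UP$ and $R$.}
For $\omega,\omega'\in\bigwedge^2V\cong\bigwedge^3V^*$ put $[\omega,\omega']=(\bigwedge^3g)(\omega,\omega')$, a cubic form in $g$. We also write $L$ for $e\wedge e'$. Let
\[Y_0=\{g:\ker g\cap L^\perp\neq0\},\qquad Y_e=\{g:\rank g|_{e^\perp}\leq2\},\]
and define $Y_{e'}$ likewise. These are irreducible of codimension $3$. The ideal of the symmetric determinantal variety $Y_e$ is generated by the minors $[e\wedge a,e\wedge b]$. The ideal of $Y_0$ is generated by the $[L,\omega]$, since these are the maximal minors of a $1$-generic matrix \cite{E}.

We claim that every common zero of $P,\partial_UP,R$ lies in $Y_0\cup Y_e\cup Y_{e'}$. Suppose that $\det(g+\lambda N)=0$ for all $\lambda$ and that $g\notin Y_0$. Then $g$ maps the nonzero kernel of the form $g|_{L^\perp}$ injectively to $L$. For $w\neq0$ in this kernel and $a=gw$, splitting off a hyperbolic plane shows that $g+\lambda N$ is degenerate on $a^\perp/w$ for all $\lambda$. If the kernel has dimension $1$, the coefficient of $\lambda$ shows that $a$ divides $N$. If it has dimension $2$, we can choose $w$ so that $a=e$. In both cases $g\in Y_a$ for a factor $a$ of $N$, as claimed. In particular $P,R,\partial_UP$ is a regular sequence.

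\step{Step 4: a second limit of the identity.}
Let $x,s$ be general and write $Q=Q(x,s)$. We show that
\begin{equation}
\label{eq:ideal}
\partial_UQ=0\qquad\text{and}\qquad\dot Q\,\partial_UP\in(P,R,Q).
\end{equation}
Apply \eqref{eq:quad} to $u(x),-u(s_1),-u(s_2),-u(s_3)$, with the $s_i$ near $s$, and translate $z$ by $\sum u(s_i)-u(s)$. The last three functions become $\theta(z+d_i)\theta(z+b-d_i)$, where $d_i=u(s_i)-u(s)$ and $b=u(x)+\sum u(s_i)-2u(s)$. Take divided differences and let $s_i\to s$. With $\tilde\theta(z)=\theta(z+u(x)+u(s))$, we obtain a nontrivial relation
\[\bigl(\alpha'(D_U^2+D_{\dot U})+\beta'D_U+\gamma'\bigr)\theta\cdot\tilde\theta=\kappa'\,\theta(z+2u(s))\,\theta(z+u(x)-u(s)).\]

By Steps 1 and 2 the product on the right has multiplicity $6$. If $\alpha'=0$, the terms of degrees $6$, $7$ and $8$ give in turn $\kappa'=0$, $\beta'=0$ and $\gamma'=0$. So we may take $\alpha'=1$. In degree $6$ we find
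\[RQ-2\,\partial_UP\,\partial_UQ+P\,\partial_U^2Q=\kappa'f_+RQ^-,\]
where $Q^-$ is the leading term of $\theta(z+u(x)-u(s))$. By Step 3 the quadric $\partial_UQ$ lies in $(P,R)$, so it is zero. Then $Q^-$ is proportional to $Q$.

Let $Q_4$ be the quartic term of $\tilde\theta$. Modulo $(P,R,Q)$, the only term of degree $7$ in the relation is $-2\,\partial_UP\,\partial_UQ_4$. Since $d\tilde\theta/ds=\partial_U\tilde\theta$, we have $\partial_UQ_4=\dot Q$. This proves \eqref{eq:ideal}.

\step{Step 5: proof of (3).}
Suppose that $L(s)$ is nonconstant and that the $N(s)$ have no common factor. We claim that
\begin{equation}
\label{eq:span}
\dot Q\in\Cb Q+\Cb R.
\end{equation}
If $Q$ vanishes on none of $Y_0,Y_e,Y_{e'}$, then $P,R,Q,\partial_UP$ is a regular sequence and \eqref{eq:span} follows from \eqref{eq:ideal}. Otherwise we use the symmetry of $Q$ in $x$ and $s$ to determine it up to a scalar.

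\begin{itemize}
\item[(a)] Suppose $Q$ vanishes on $Y_0$. Then $Q=[L(s),\omega]=[L(x),\omega']$ for some $\omega,\omega'$. The kernel of $[\,,]$ on $\Sym^2\bigwedge^2V$ is $\bigwedge^4V$, whose nonzero elements have rank $6$. So $L(s)\,\omega=L(x)\,\omega'$ in $\Sym^2\bigwedge^2V$, and $Q$ is a multiple of $[L(s),L(x)]$.
\item[(b)] Suppose $Q$ vanishes on $Y_e$. Then $Q$ depends only on $g|_{e(s)^\perp}$. It also depends only on $g|_{e(x)^\perp}$, for a suitable factor $e(x)$ of $N(x)$. So it depends only on the $3\times3$ block $g|_{\langle e(s),e(x)\rangle^\perp}$, and it vanishes when this block is singular. Thus $Q$ is a multiple of $[\omega,\omega]$, where $\omega=e(s)\wedge e(x)$.
\end{itemize}

Fix a general $v\in V^*$, and write $\omega_v\in v^\perp$ for the contraction of $\omega$ with $v$. A matrix $g$ with kernel $\Cb v$ is the inverse of a nondegenerate symmetric form $n$ on $v^\perp$. For such $g$ we have $P=0$ and $\partial_UP\neq0$, and $[\omega,\omega']=n(\omega_v,\omega'_v)$ up to a common nonzero factor. By \eqref{eq:ideal}, $\dot Q$ vanishes at all such $n$ satisfying the two linear conditions $R=Q=0$. The nondegenerate solutions of these conditions are dense among all solutions.

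In case (a) it follows that $\dot L_vL(x)_v$ lies in the span of $L_v^2$ and $L_vL(x)_v$. So $\dot L_v$ is proportional to $L_v$ for general $v$, and $L(s)$ is constant, contrary to assumption. In case (b) it follows that $\omega_v\dot\omega_v$ lies in the span of $L_v^2$ and $\omega_v^2$. So $\dot\omega$ is proportional to $\omega$, and $\dot Q\in\Cb Q$. This proves \eqref{eq:span}.

Let $U^{(k)}$ be the $k$th derivative of $U$. We show by induction that $\partial_{U^{(k)}(s)}Q(x,s)=0$ for all $x,s$. The case $k=0$ is in \eqref{eq:ideal}. Given the case $k$, setting $x=s$ gives $\partial_{U^{(k)}}R=0$. Then \eqref{eq:span} gives $\partial_{U^{(k+1)}}Q=-\partial_{U^{(k)}}\dot Q=0$.

Hence $\partial_{U(s')}R(s)=0$ for all $s,s'$. This says that $N(s')$ vanishes on $L(s)^\perp$, so one of its factors lies in $L(s)$. For general $s'$, some factor of $N(s')$ therefore lies in every $L(s)$. The intersection of the $L(s)$ has dimension at most $1$, so this factor does not depend on $s'$. This contradiction proves (3).
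\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:prym} it is enough to exclude Jacobian factors and quadrisecant curves. We apply Theorem \ref{thm:theta} to the sextics of Lemma \ref{lemma:sextics}.

If $\IJac(X)$ has a nonzero Jacobian factor then $\theta$ satisfies the KP equation \cite[IIIb, \S4]{M}. This has the form $(D_U^4+E)\theta\cdot\theta=0$, with $0\neq U\in T$ and $E$ of order at most $2$. By Lemma \ref{lemma:hirota}, $\rank U_t\leq1$ on every $\cT_{jk}$. Lemma \ref{lemma:cubic}(2) extends this to all $t$. So $U$ is a cube, contradicting the smoothness of $X$.

Now let $u:C\to\IJac(X)$ be a quadrisecant curve. By Proposition \ref{prop:local}(1), the $3\times3$ minors of $U(s)_t$ vanish on every $\cT_{jk}$, and hence for all $t$. A linear system of quadrics of rank at most $2$ either has a common linear factor or involves only two variables. In the first case the square of that factor divides $U(s)$. So in both cases
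\[U(s)\in\Sym^3L(s)\]
for a $2$-dimensional subspace $L(s)\subset V$. For general $s$ the binary cubic $U(s)$ is not a cube. So the discriminant $r_s(t)$ of $U(s)_t\in\Sym^2L(s)$ is a nonzero quadratic form in $t|_{L(s)}$.

Define $\phi:\IJac(X)\to\Pic^0(C)$ by $\phi(b)=(2u)^*\cO(\Theta_b-\Theta)$, where $\Theta_b$ is the translate of $\Theta$ by $b$. Its image has the same dimension as the span of the $U(s)$. By Theorem \ref{thm:theta}(1), the map $Z\mapsto(2u)^*\cO(\Theta_Z)$ on $\cH_{jk}$ is a translate of $-\phi\circ\AJ$. There are two cases.

\step{Case 1: $L(s)$ is nonconstant, or the $U(s)$ are all proportional.}
We first find points $p,p'\in\Pb^4$ such that
\begin{equation}
\label{eq:points}
\rank U(s)_t=2\quad\text{whenever }U(s)\neq0\text{ and }t(p)t(p')\neq0.
\end{equation}
If the $U(s)$ are proportional, take the two linear factors of $r_s$.

Suppose that $L(s)$ is nonconstant. By Lemma \ref{lemma:cubic}(2) there is an $\cH_{jk}$ on which $r_s(t)$ is not identically zero. On each such family, Proposition \ref{prop:local}(3) gives a common factor of the $U(s)_t$. It must be the unique point $p$ common to all the $L(s)$. Write $L(s)=\langle p,y\rangle$. Then $U(s)_t\equiv\ell_s(t)y^2$ mod $p$ for a linear form $\ell_s$, and the cubic $r_s\ell_s$ vanishes on every $\cT_{jk}$. So $\ell_s=0$, which means that $U(s)=p^2v(s)$ for some $v(s)\in V$. Since $T$ contains no nonzero cube, \eqref{eq:points} holds with $p'=p$.

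Suppose that $t(p)t(p')$ does not vanish on $\cT_{jk}$. By \eqref{eq:points} and Proposition \ref{prop:local}(2), the map $\phi\circ\AJ$ takes countably many values on a dense open subset of $\cH_{jk}$. So it is constant there, and by Lemma \ref{lemma:sextics}(2) it is constant on $\Gamma_j$.

Thus, if $\phi\circ\AJ$ is nonconstant on $\Gamma_j$, then $t(p)t(p')$ vanishes on $\cT_{jk}$ for all skew pairs $(j,k)$. By Lemma \ref{lemma:cubic}(1), $\Gamma_j$ is then a cone with vertex $p$ or $p'$. There are at most two such cones, which contradicts Lemma \ref{lemma:generate}.

\step{Case 2: $L(s)=L$ is constant and the $U(s)$ are not all proportional.}
Every plane in $\Pb(\Sym^3L)$ contains a cube. So the $U(s)$ span a space of dimension $2$, and the image of $\phi$ is an abelian surface.

By Lemma \ref{lemma:sextics}(1), the hyperplane $\{t=0\}$ of a general $Z\in\cH_{jk}$ meets $\Pb(L)$ in a single point. The kernel of $U\mapsto U_t$ on $\Sym^3L$ is spanned by a cube. So the $U(s)_t$ sweep out a pencil of binary quadrics, whose general member has rank $2$. The finite set of $s$ where the rank drops depends only on the point $\Pb(L)\cap\{t=0\}$. By Proposition \ref{prop:local}(2), $\phi\circ\AJ$ is locally constant on the fibers of the resulting map $\cH_{jk}\dashrightarrow\Pb(L)$. Hence $\phi(\AJ(\Gamma_j))+\phi(\AJ(\Gamma_k))$ has dimension at most $1$ for every skew pair.

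The sum of two irreducible curves in an abelian variety is a curve only if both are translates of one elliptic curve. Let $I$ be as in Lemma \ref{lemma:generate}. Any two distinct elements of $I$ form a skew pair. If $I=\{j\}$ then $\Gamma_j$ is not a cone, so $(j,j)$ is a skew pair. In either case the curves $\phi(\AJ(\Gamma_j))$ with $j\in I$ are all translates of one elliptic curve. They cannot generate an abelian surface, which contradicts Lemma \ref{lemma:generate}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not hold up to isogeny. For the Fermat quartic, each character of the diagonal group $(\Zb/4\Zb)^4$ occurs at most once in $H^3(X;\Cb)$, so $\IJac(X)$ is isogenous to a product of elliptic curves.

Nor does it hold for unpolarized factors, even for the Klein quartic. In that case $H_3(X;\Zb)$ is a rank one module over $\Zb[\zeta]$, where $\zeta$ is the automorphism of order $61$ used in \cite{Fa}. After extending scalars to $\Zb[e^{2\pi i/61},1/61]$, the polarization class $\eta$ becomes a sum of $30$ divisor classes of square zero. So some power of $61$ times $\eta^{29}/29!$ is an integral combination of products of divisors. By \eqref{eq:24}, the class $24\,\eta^{29}/29!$ is also algebraic. Hence $\eta^{29}/29!$ is an integral combination of classes of curves, and the identity of $\IJac(X)$ factors through the product of their Jacobians. So $\IJac(X)$ is a direct factor of a product of Jacobians once the polarizations are forgotten.
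\end{remark}

\end{document}
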